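\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\mm}{mm}

\title[Symplectic quasi-states on the four-torus]{Symplectic quasi-states on the four-torus via spectral numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the standard symplectic $4$-torus carries non-linear symplectic quasi-states. So do all $4$-tori with a constant symplectic form, products of two surfaces of positive genus, and compact ball quotients. The quantum homology of these manifolds has no field summand, so the method of Entov and Polterovich does not apply. We use instead a self-dual Lagrangian spectral number attached to a point reflection of the universal cover. On the torus the quasi-state satisfies Lagrangian control on entire Lagrangian cobordism classes. On irrational tori it is not induced by any Hofer-Lipschitz quasimorphism.
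\end{abstract}
\maketitle

\section{Introduction}
Leclercq and Zapolsky \cite{LZ} attach spectral invariants to a monotone Lagrangian $L\subset(M,\omega)$ with non-zero quantum homology. Bisgaard \cite{Bis} showed that the resulting asymptotic invariant $\sigma_L:\widetilde{\Ham}(M,\omega)\to\R$ depends only on the elementary Lagrangian cobordism class of $L$. The model for $\sigma_L$ is the Calabi quasimorphism of Entov and Polterovich \cite{EP03}. Restricted to autonomous Hamiltonians, that quasimorphism gives a non-linear \emph{symplectic quasi-state} \cite{EP06}: a monotone functional which is linear on Poisson commuting functions without being linear.

On a torus the analogy breaks down. For $L=\{p=0\}$ and $F=f(q)$ of mean zero one has $\sigma_L(\phi_F)=\max f$, which is not even odd in $F$. Whether a torus of dimension at least four carries any non-linear symplectic quasi-state is a basic open question of the subject (see \cite{En}, \cite{PR}). We answer it affirmatively in dimension four. The idea is to intersect the graph of a Hamiltonian diffeomorphism with the graph of a point reflection rather than with the diagonal. This produces a single spectral number, and duality forces it to be odd.

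\subsection{Setting and notation}\label{setting}
Let $\B^k\subset\C^k$ be the unit ball with any positive multiple of its complex hyperbolic K\"ahler metric. Throughout, $(M,\omega)$ is a closed connected K\"ahler surface whose universal cover $\wh M$ is one of
\[
\C^2,\qquad \B^1\times\C,\qquad \B^1\times\B^1,\qquad \B^2 .
\]
We call the first the \emph{flat case}. It includes every torus $\R^4/\Z^4$ with a constant symplectic form. We write $\Gamma$ for the deck group, $\wh F$ for the lift to $\wh M$ of a map $F$ on $M$, and $N_r(Z)$ for the closed $r$-neighborhood of a set $Z$. Let $\Gamma_0\le\Gamma$ consist of the translations in the flat case, and of the elements which do not permute the factors in the other cases. It has finite index.

We fix a base point $o\in\wh M$. In the flat case $o=0$. Otherwise we write $\wh M=Y\times Y'$, where $Y$ is the first factor and $Y'$ may be a point. An \emph{axis} is a geodesic of $Y$ along which some element of $\Gamma_0$ acts by a non-trivial translation. There are countably many axes, and we choose $o$ so that its $Y$-coordinate lies on none of them.

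Let $\iota$ be the geodesic symmetry of $\wh M$ at $o$. Center each ball factor at $o$ and apply to it a suitable multiple of the map $z\mapsto z/\sqrt{1-|z|^2}$. This identifies $\wh M$ symplectically with the standard $\R^4$ in such a way that $\iota(z)=-z$. We use these \emph{Darboux coordinates} freely, and put $\lambda_z=\frac12\omega(z,\cdot)$. Distances and gradients refer to the K\"ahler metric unless stated otherwise. Our sign convention is $\omega(X_H,\cdot)=-dH$, and $\phi_H$ is the time-one map of $X_H$. For a quasimorphism or for $\sigma_L$, it stands for the class of the flow in $\widetilde{\Ham}(M,\omega)$.

\section{Main results}

\subsection{Symplectic quasi-states}
\begin{definition}[\cite{EP06}]\label{defqs}
A \emph{symplectic quasi-state} is a functional $\zeta:C(M)\to\R$ such that $\zeta(1)=1$, such that $F\le G$ implies $\zeta(F)\le\zeta(G)$, and such that
\[
\zeta(aF+G)=a\zeta(F)+\zeta(G)
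\]
whenever $a\in\R$ and $F,G\in C^\infty(M)$ satisfy $\{F,G\}=0$.
\end{definition}

\begin{theorem}\label{thmqs}
Every $(M,\omega)$ as in Section \ref{setting}, and in particular the standard $4$-torus, carries a symplectic quasi-state $\zeta$ with the following properties.
\begin{enumerate}[(i)]
\item $\zeta(F\circ\psi)=\zeta(F)$ for all $\psi\in\Ham(M,\omega)$.
\item $\zeta(F)=0$ if $\supp F$ is displaceable by a Hamiltonian diffeomorphism.
\item $\zeta(f\circ F)=f(\zeta(F))$ for all $f\in C(\R)$.
\end{enumerate}
In particular $\zeta$ is not linear.
\end{theorem}

On surfaces, non-linear symplectic quasi-states can be built by topological means, following Aarnes \cite{Aa} (see \cite{EP06} and, for invariant examples in positive genus, \cite{Py}, \cite{PR}). Dickstein and Zapolsky \cite{DZ} found obstructions to such constructions in higher dimensions. There the known examples on closed manifolds go back to a field summand of quantum homology, possibly bulk-deformed \cite{EP03}, \cite{EP06}, \cite{Us}, \cite{FOOO}. For our manifolds quantum homology is ordinary homology, which has no such summand. To our knowledge Theorem \ref{thmqs} gives the first examples on closed aspherical manifolds of dimension greater than two.

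For the zero section of $T^*T^n$ the invariant $\sigma_L$ does give a quasi-state \cite{MVZ}, \cite{Sh}. This rests on a uniform bound for the Lagrangian spectral norm in a disc bundle. The example in the introduction shows that there is no such bound on the closed torus.

\subsection{A self-dual spectral number}
Let $\mathcal B$ be the space of smooth functions $H:\wh M\to\R$ for which $\sup|H|+\sup|\nabla H|$ is finite. A \emph{twisted orbit} of $H$ is a trajectory $\gamma:[0,1]\to\wh M$ of $X_H$ with $\gamma(1)=\iota\gamma(0)$. Twisted orbits correspond to the intersection points of two Lagrangians, the graphs of $\phi_H$ and of $\iota$. The action of a trajectory is
\[
\mathcal A_H(\gamma)=\int_0^1H(\gamma(t))\,dt-\int\gamma^*\lambda .
\]
We call $\theta:\wh M\to\wh M$ \emph{admissible} if it is the time-one map of an isotopy $\theta_s$ which is generated by a bounded Hamiltonian and for which $D\theta_s$ and $D\theta_s^{-1}$ are uniformly bounded.

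\begin{proposition}\label{propc}
There is a function $c:\mathcal B\to\R$ with the following properties.
\begin{enumerate}[(a)]
\item \emph{(Spectrality)} $c(H)$ is the action of a twisted orbit of $H$.
\item \emph{(Variation)} Let $H^s$ be a smooth family over a compact interval, bounded in $\mathcal B$. Then $u(s)=c(H^s)$ is Lipschitz. Wherever $u'(s)$ exists, there are twisted orbits $\gamma_\pm$ of $H^s$ of action $u(s)$ such that
\[
\int_0^1\partial_sH^s(\gamma_-(t))\,dt\le u'(s)\le\int_0^1\partial_sH^s(\gamma_+(t))\,dt .
\]
\item \emph{(Monotonicity)} $\inf(H-K)\le c(H)-c(K)\le\sup(H-K)$.
\item \emph{(Duality)} $c(-H)=-c(H)$.
\item \emph{(Quasi-invariance)} For every admissible $\theta$ there is a constant $C_\theta$ such that $|c(H\circ\theta)-c(H)|\le C_\theta$ for all $H\in\mathcal B$.
\item \emph{(Max formula)} If $H_1,H_2\ge0$ have disjoint supports, then
\[
c(H_1+H_2)=\max\{c(H_1),c(H_2)\}.
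\]
\end{enumerate}
\end{proposition}

We have no triangle inequality for $c$, so we do not homogenize it as one does to define $\sigma_L$. We use it only to decide which of two complementary sets is the bigger one. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, and for $H\in C^\infty(M)$ put
\[
e(H):=\lim_{k\to\mathcal U}c(k\wh H)\in[-\infty,\infty].
\]
By Proposition \ref{propc}, $e$ is monotone and odd.

\begin{definition}
A closed set $Z\subset M$ is \emph{large} if $e(H)=+\infty$ for every smooth $H:M\to[-1,1]$ which equals $1$ near $Z$.
\end{definition}

Theorem \ref{thmqs} follows from the next result.

\begin{theorem}\label{thmlarge}
Any two large sets intersect, and $\Ham(M,\omega)$ maps large sets to large sets. If $F,G\in C^\infty(M)$ Poisson commute, then some fiber of $(F,G):M\to\R^2$ is large.
\end{theorem}

The number $\zeta(F)$ will be the value of $F$ on its unique large level set. Hence
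\begin{equation}\label{control}
\min_ZF\le\zeta(F)\le\max_ZF\qquad\text{for every large set }Z.
\end{equation}

\begin{remark}
Several ingredients are borrowed. For compactly supported $H$, the number $c(H)$ is the value at one point of the Chaperon--Sikorav graph selector of Viterbo's compactified graph \cite{Vi}. It is a classical analogue of the formula for the Wigner function in terms of the parity operator \cite{Ro}. A max formula for the usual spectral invariants is due to Humili\`ere, Le Roux and Seyfaddini \cite{HLS}. In Section \ref{secmain}, Step 4 adapts Ostrover's displacement argument \cite{Os}, and Step 5 is in the spirit of Wheeler's theorem that quasi-states on one-dimensional spaces are linear \cite{Wh}.
\end{remark}

\subsection{The torus and Lagrangian cobordism}
In this subsection $M=\R^4/\Gamma$ is a torus. By a \emph{subtorus} we mean a closed connected subgroup. An \emph{elementary Lagrangian cobordism} $V:L'\rightsquigarrow L$ is here a connected Lagrangian $V\subset\R^2\times M$ with two horizontal ends, modelled on closed connected Lagrangians $L'$ and $L$. It is \emph{weakly exact} if the symplectic form vanishes on $\pi_2(\R^2\times M,V)$.

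\begin{theorem}\label{thmtorus}
Every coisotropic subtorus of $M$ is large. If $L$ is a Lagrangian subtorus and $V:L'\rightsquigarrow L$ is a weakly exact elementary Lagrangian cobordism, then $L'$ is large.
\end{theorem}

Suppose that $F$ has mean zero and equals a constant $a$ on such an $L'$. Then $\sigma_L(\phi_F)=a$ by \cite{Bis}, and $\zeta(F)=a$ by (\ref{control}). So one quasi-state reproduces these values of $\sigma_L$ for all Lagrangian subtori $L$ at once.

\begin{corollary}\label{cortorus}
For $x\in M$ put $\zeta_x(F):=\zeta(F(\cdot+x))$. These are pairwise distinct symplectic quasi-states satisfying (i)--(iii) of Theorem \ref{thmqs}. Their average over $M$ is a symplectic quasi-state which satisfies (ii) and is invariant under the identity component $\Symp_0(M,\omega)$.
\end{corollary}

Entov, Polterovich and Zapolsky \cite{EPZ} showed that a quasi-state coming from a Hofer-Lipschitz quasimorphism is almost additive on almost commuting functions. Ours need not be. Recall that a homogeneous quasimorphism $\mu$ on $\widetilde{\Ham}(M,\omega)$ with the \emph{Calabi property} satisfies $\mu(\phi_F)=\int_MF\omega^2$ whenever $\supp F$ is displaceable.

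\begin{theorem}\label{thmirr}
Suppose that $[\omega]$ is not a multiple of a rational class. Then there are $\kappa>0$ and smooth functions $F_j,G_j:M\to[0,1]$ such that
\[
\max|\{F_j,G_j\}|\to0\qquad\text{and}\qquad\zeta(F_j+G_j)-\zeta(F_j)-\zeta(G_j)\ge\kappa .
\]
No Hofer-Lipschitz homogeneous quasimorphism $\mu$ on $\widetilde{\Ham}(M,\omega)$ satisfies $\mu(\phi_F)=\zeta(F)$ for all $F$ of mean zero, and none has the Calabi property.
\end{theorem}

\subsection{What happens in higher dimensions?}
Proposition \ref{propc} and Steps 1 and 2 of Section \ref{secmain} hold on tori of every dimension. Dimension four enters because the regular fibers of a commuting pair are then unions of Lagrangian tori. We do not know whether Theorem \ref{thmlarge} holds on $T^{2n}$ for $n\ge3$, nor whether $\zeta$ depends on $\mathcal U$. We also stress that Definition \ref{defqs} concerns smooth commuting functions, as in \cite{EP06}. We make no claim about continuous functions which commute only in a $C^0$ sense.

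\section{Preliminaries on generating functions}\label{secgf}
Let $Q$ be a non-degenerate quadratic form of index $i$ on $\R^k$, and let $W:\R^k\to\R$ be smooth with $W-Q$ and $\nabla(W-Q)$ bounded. Put $W^{-\infty}:=\{W<-N\}$ for a large $N$. With $\Z_2$-coefficients we have $H_i(\R^k,W^{-\infty})\cong\Z_2$. The \emph{minimax} of $W$ is
\[
\mm(W):=\inf\{a\ |\ H_i(\{W<a\},W^{-\infty})\to H_i(\R^k,W^{-\infty})\text{ is onto}\}.
\]
It is a critical value of $W$. It is monotone and $1$-Lipschitz for the uniform norm, and $\mm(-W)=-\mm(W)$ \cite{Vi}.

A \emph{generating function} for a Lagrangian $\Lambda\subset T^*S^4$ is a function $S(m,\xi)$ on $S^4\times\R^k$ with three properties. First, $S-Q$ is bounded with bounded gradient, for some $Q$ as above. Second, $0$ is a regular value of $\partial_\xi S$. Third, $(m,\xi)\mapsto(m,\partial_mS)$ maps $\{\partial_\xi S=0\}$ diffeomorphically onto $\Lambda$. We use two classical results.
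\begin{itemize}
\item \emph{Existence} \cite{Si}, \cite{Th}. A smooth path of Lagrangians Hamiltonian isotopic to the zero section has a smooth path of generating functions, which equal $Q$ outside a compact set.
\item \emph{Uniqueness} \cite{Vi}, \cite{Th}. Two generating functions of such a Lagrangian agree after adding constants, adding non-degenerate quadratic forms in new variables, and composing with fiber-preserving diffeomorphisms. In particular the function $m\mapsto\mm(S(m,\cdot))$ depends only on $\Lambda$ and on the function which $S$ induces on $\Lambda$.
\end{itemize}
We also need the following form of a standard fact.

\begin{lemma}\label{lemder}
Let $W_s$ be a smooth family over a compact interval such that $W_s-Q$ depends only on $s$ outside a fixed compact set. Then $u(s)=\mm(W_s)$ is Lipschitz. If $u'(s_0)$ exists, it lies between the minimum and the maximum of $\partial_sW_{s_0}$ on the set of critical points of $W_{s_0}$ of value $u(s_0)$.
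\end{lemma}
\begin{proof}
The first claim holds because $\partial_sW_s$ is bounded. Suppose $\partial_sW_{s_0}>\beta$ on the set in question. Approximate $W$ in $C^1$ by families $W^j$ which agree with $W$ outside a fixed compact set and which, for all but finitely many $s$, are Morse with distinct critical values. The continuous functions $u_j(s)=\mm(W^j_s)$ converge uniformly to $u$. Away from finitely many $s$, the function $u_j$ follows a smooth branch of critical values, so $u_j'(s)$ is the value of $\partial_sW^j_s$ at a critical point of value $u_j(s)$. By compactness, $u_j'\ge\beta$ on a fixed neighborhood of $s_0$ for all large $j$. Hence $u'(s_0)\ge\beta$. The upper bound is proved in the same way.
\end{proof}

\section{Preliminaries on Lagrangian tori}\label{sectori}
Let $T\subset M$ be an embedded Lagrangian torus. A \emph{lift} of $T$ is a component $\wh T$ of its preimage in $\wh M$. The lifts form a locally finite family on which $\Gamma$ acts transitively. The stabilizer $A\le\Gamma_0$ of $\wh T$ is free abelian of rank at most two, and $\wh T/A$ is a torus.

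Since $M$ is closed and non-positively curved, $\Gamma$ acts by semisimple isometries. By the flat torus theorem \cite[II.7.1]{BH}, $A$ acts cocompactly on a flat convex subset of $\wh M$. Hence there is $r=r(T)$ such that every lift of $T$ is within Hausdorff distance $r$ of a closed convex set.

In the flat case let $E\subset\R^4$ be the linear span of $A$. We call $\wh T$ \emph{essential} if $E$ is a Lagrangian plane. A Lagrangian complement of $E$ then identifies $\R^4/A$ with $T^*T^2$, so that $E/A$ is the zero section and $\iota(q,p)=(-q,-p)$. Since $\wh T$ is connected, the inclusion $\wh T/A\subset T^*T^2$ is surjective on $\pi_1$, hence bijective on $\pi_1$. So there is a unique $p(\wh T)\in\R^2$ for which $(p-p(\wh T))\,dq$ is exact on $\wh T/A$.

\begin{theorem}[Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}]\label{thmDGI}
Every closed exact Lagrangian in $T^*T^2$ is Hamiltonian isotopic to the zero section.
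\end{theorem}

The isotopy can be taken to have compact support. Its lift to $\R^4$ then has an admissible time-one map.

Finally, let $\Phi=(F,G):M\to\R^2$ satisfy $\{F,G\}=0$. By the Arnold--Liouville theorem each regular fiber of $\Phi$ is a finite union of Lagrangian tori. Over a disc of regular values $\Phi$ is a trivial fibration.

\section{Proofs of results}
We first deduce the other results from Proposition \ref{propc} and Theorem \ref{thmlarge}. These two are proved in Sections \ref{secc} and \ref{secmain}.

\begin{proof}[Proof of Theorem \ref{thmqs}]
Let $F\in C^\infty(M)$. By Theorem \ref{thmlarge} with $G=0$, some level set of $F$ is large. It is unique because large sets intersect. Let $\zeta(F)$ be the value of $F$ on it. Then $\zeta(F+a)=\zeta(F)+a$ for constants $a$, and $\zeta(1)=1$. Evaluating at an intersection point of two large sets gives monotonicity and (\ref{control}).

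A closed set containing a large set is large. So if $\{F,G\}=0$ and the fiber of $(F,G)$ over $b$ is large, then $\zeta(h(F,G))=h(b)$ for all $h\in C^\infty(\R^2)$. This gives linearity on commuting functions, as well as (iii) for smooth $f$ and $F$.

Property (i) follows from the invariance of large sets. The same invariance shows that no large set is displaceable. If $\zeta(F)\ne0$ then $\supp F$ contains a large set, and this proves (ii).

The functional $\zeta$ is $1$-Lipschitz for the uniform norm, so it extends to $C(M)$ with all these properties. Finally, $1$ is a finite sum of functions with displaceable supports, so $\zeta$ is not linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtorus}]
Let $E\subset\R^4$ be a coisotropic linear subspace and let $K\in\mathcal B$ be invariant under translations by $E$. Then $X_K$ takes values in $E^\omega\subset E$. A twisted orbit therefore satisfies $-2\gamma(0)=\gamma(1)-\gamma(0)\in E$, so it lies in $E$. The variation property for the family $sK$ gives
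\begin{equation}\label{linear}
c(K)=K(0).
\end{equation}

Suppose $E$ covers a subtorus and $H:M\to[-1,1]$ equals $1$ near this subtorus. Then $\wh H\ge K$ for some $E$-invariant $K\in\mathcal B$ with $K(0)=1$. Thus $c(k\wh H)\ge k$, and the subtorus is large.

Now let $L=E/A$ be a Lagrangian subtorus, where $A=E\cap\Gamma$. By a theorem of Barraud and Su\'arez \cite[Theorem 1.2]{BS}, the inclusion of either end of a weakly exact elementary cobordism is surjective on $\pi_1$. Hence $V$ lifts to a cobordism in $\R^2\times\R^4/A=\R^2\times T^*T^2$ with the zero section as one end. This lift is exact because $H^1(V;\R)\to H^1(L;\R)$ is injective. So its other end is an exact Lagrangian, which projects to $L'$.

By Theorem \ref{thmDGI}, a compactly supported Hamiltonian diffeomorphism of $T^*T^2$ takes the zero section to this end. Let $\theta$ be its admissible lift. If $H:M\to[-1,1]$ equals $1$ near $L'$, then $\wh H\circ\theta\ge K$ with $K$ as before. Therefore $c(k\wh H)\ge k-C_\theta$.
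\end{proof}

\begin{proof}[Proof of Corollary \ref{cortorus}]
Translations normalize $\Ham(M,\omega)$, so each $\zeta_x$ has the properties of $\zeta$. If $l:M\to\R/\Z$ is a non-trivial homomorphism, the identity component of its kernel is a coisotropic subtorus. So $\zeta_x(f\circ l)=f(l(x))$ for all $f$, and these values determine $x$.

The function $x\mapsto\zeta_x(F)$ is continuous. Its average is a symplectic quasi-state which satisfies (i) and (ii) and is invariant under translations. Every flux class is realized by a path of translations, so the translations and $\Ham(M,\omega)$ generate $\Symp_0(M,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmirr}]
Each homomorphism $l:M\to\R/\Z$ defines a constant vector field $X_l$. We claim that some $X_l$ is not a multiple of a vector of $\Gamma$. Otherwise, for a basis $l_1,\dots,l_4$ of the homomorphisms, we have $X_{l_i}=a_iu_i$ with linearly independent $u_i\in\Gamma$. Since $\sum a_iu_i$ is also a multiple of a vector of $\Gamma$, the $a_i$ are commensurable. Then $[\omega]$ is a multiple of a rational class, contrary to our assumption.

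For such an $l$ the constants $\{l,l'\}$ form a dense subgroup of $\R$. Choose $l'_j$ with $0\neq\epsilon_j:=\{l,l'_j\}\to0$, and put $P_j=(l,l_j'):M\to T^2$. For the standard bracket on $T^2$ we have
\[
\{f\circ P_j,g\circ P_j\}=\epsilon_j\{f,g\}\circ P_j .
\]
So the flow of $\epsilon_j^{-1}f\circ P_j$ covers the flow of $f$, and preimages of displaceable sets are displaceable.

Fix a smooth partition of unity $f_1,\dots,f_N$ on $T^2$ with displaceable supports. Then $\zeta(f_i\circ P_j)=0$ for all $i$, while $\zeta(1)=1$. Hence for some $i=i(j)$ the functions
\[
F_j=(f_1+\dots+f_{i-1})\circ P_j,\qquad G_j=f_i\circ P_j
\]
have the required properties with $\kappa=1/N$.

Let $\mu$ be a Hofer-Lipschitz homogeneous quasimorphism. The Hofer distance between $\phi_{tF}\phi_{tG}$ and $\phi_{t(F+G)}$ is at most $t^2\max|\{F,G\}|$. As in \cite{EPZ}, it follows that
\[
|\mu(\phi_{F+G})-\mu(\phi_F)-\mu(\phi_G)|\le C\bigl(t^{-1}+t\max|\{F,G\}|\bigr)\qquad\forall\ t>0 .
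\]
So the left side tends to zero with the bracket, and $\mu$ cannot induce $\zeta$. If $\mu$ had the Calabi property, the functional $F\mapsto(\int F\omega^2-\mu(\phi_F))/\int\omega^2$ would equal $1$ at $1$ and vanish on functions with displaceable support. We used nothing else about $\zeta$, so the same contradiction would follow.
\end{proof}

\subsection{The spectral number of a point reflection}\label{secc}
Here we prove Proposition \ref{propc}, beginning with compactly supported Hamiltonians.

\subsubsection{Definition, spectrality, variation and duality}
Let $H\in C_c^\infty(\R^4)$. For $z\in\R^4$ let $\gamma_z$ be the trajectory from $z$ to $z'=\phi_H(z)$, and put
\[
m(z)=\tfrac12(z+z'),\qquad g(z)=\mathcal A_H(\gamma_z)+\tfrac12\omega(z,z').
\]
The differential of $z\mapsto\mathcal A_H(\gamma_z)$ is $\lambda-\phi_H^*\lambda$. It follows that $dg=\omega(z-z',dm)$. Thus
\[
z\mapsto\bigl(m(z),\,\omega(z-z',\cdot)\bigr)\in T^*\R^4
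\]
is an exact Lagrangian embedding with primitive $g$. It agrees with the zero section outside a compact set. So it extends to a Lagrangian $\Lambda_H\subset T^*S^4$, parametrized by $z\in S^4=\R^4\cup\{\infty\}$. The path $\Lambda_{tH}$ is a Hamiltonian isotopy from the zero section.

Call a generating function $S$ of $\Lambda_H$ \emph{normalized} if it induces the primitive $g$, or equivalently if it vanishes at the fiberwise critical point over $\infty$. For such an $S$ we define
\[
c(H):=\mm(S(0,\cdot)).
\]
By uniqueness this does not depend on $S$.

The critical points of $S(0,\cdot)$ correspond to the points with $z'=-z$. At these $g(z)=\mathcal A_H(\gamma_z)$, which proves (a). Replacing $H$ by $-H$ exchanges $z$ and $z'$. So $-S$ is a normalized generating function of $\Lambda_{-H}$, which proves (d).

Let $H^s$ be a smooth family supported in a fixed compact set, and let $S^s$ be a smooth family of normalized generating functions, obtained from the existence theorem by adding constants. For fixed $z$, the first variation of the action gives
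\begin{align*}
\partial_sg&=\int_0^1\partial_sH^s(\gamma_z)\,dt-\tfrac12\omega(z',\partial_sz')+\tfrac12\omega(z,\partial_sz')\\
&=\int_0^1\partial_sH^s(\gamma_z)\,dt+\omega(z-z',\partial_sm).
\end{align*}
On the other hand $g=S^s$ at the fiberwise critical point corresponding to $z$, so $\partial_sg=\partial_sS^s+\omega(z-z',\partial_sm)$. At that point we therefore have
\begin{equation}\label{HJ}
\partial_sS^s=\int_0^1\partial_sH^s(\gamma_z(t))\,dt .
\end{equation}
Lemma \ref{lemder} now gives (b). Property (c) is (b) applied to a linear path.

\subsubsection{The max formula}
Let $H_1,H_2\ge0$ have disjoint compact supports and put $F=H_1-H_2$. Then $H_1$ and $H_2$ are uniform limits of functions $f_1\circ F$ and $f_2\circ F$, where $f_1\in C_c^\infty((0,\infty))$ and $f_2\in C_c^\infty((-\infty,0))$ are non-negative. By (c) we may assume that $H_i=f_i\circ F$.

Choose $R>\max|f_1'|+\max|f_2'|$. Let $S_v$, $|v|\le R+1$, be a smooth family of normalized generating functions of $\Lambda_{vF}$ as above. Let $\rho:\R\to[-R-1,R+1]$ be smooth, equal to the identity on $[-R,R]$, and locally constant near infinity. For $f\in\{0,f_1,f_2,f_1+f_2\}$ define
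\[
S^f(m;\xi,v,b):=S_{\rho(v)}(m,\xi)-vb-f(b),
\]
with fiber variables $(\xi,v,b)$. We claim that $S^f$ is a normalized generating function of $\Lambda_{-f\circ F}$.

It differs from the non-degenerate form $Q(\xi)-vb$ by a bounded function with bounded gradient. The equation $\partial_bS^f=0$ reads $v=-f'(b)$, and it forces $|v|<R$. In that region the equation $\partial_\xi S^f=0$ cuts out transversely a manifold with coordinates $(z,v,b)$. By (\ref{HJ}), the two remaining equations on this manifold are
\[
b=F(z),\qquad v=-f'(b),
\]
and they are again transverse. For these values $\phi_{vF}(z)=\phi_{-f\circ F}(z)$, so $S^f$ generates $\Lambda_{-f\circ F}$. At $z=\infty$ we have $b=v=0$ and $S^f=0$. This proves the claim.

Put $W:=S^0(0;\cdot)$. We have shown that $c(-f\circ F)=\mm(W-f(b))$, and that $0$ is the only critical value of $W$. Since $f$ is bounded, all four minimax values can be computed relative to $W^{-\infty}$.

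Suppose that $\mm(W-f_1-f_2)<a<0$, and put $O_i=\{W-f_i<a\}$. The $f_i$ are non-negative with disjoint supports, so
\[
O_1\cup O_2=\{W-f_1-f_2<a\},\qquad O_1\cap O_2=\{W<a\}.
\]
Since $H_*(\{W<a\},W^{-\infty})=0$, the Mayer--Vietoris sequence gives
\[
H_*(O_1\cup O_2,W^{-\infty})=H_*(O_1,W^{-\infty})\oplus H_*(O_2,W^{-\infty}).
\]
The left side maps onto the group $\Z_2$ which defines the minimax. So one of the two summands does, and $\mm(W-f_i)\le a$ for some $i$. We also know from (c) that $c(-H_1-H_2)\le c(-H_i)\le0$. Together these give $c(-H_1-H_2)=\min_ic(-H_i)$, and (f) follows by duality.

\subsubsection{Extension to $\mathcal B$ and quasi-invariance}
Let $H\in\mathcal B$ and $R>\sup|H|+\sup|\nabla H|$. Consider the compactly supported smooth functions $\beta:\wh M\to[0,1]$ with $|\nabla\beta|\le1$ and $\beta=1$ on $N_R(o)$. They form a non-empty convex set.

A twisted orbit of $H$ or of $\beta H$ has length less than $R$. Since $d(z,\iota z)=2d(o,z)$, its endpoints are at distance less than $R/2$ from $o$. So the orbit lies in the interior of $N_R(o)$. Thus $H$ and $\beta H$ have the same twisted orbits. By (b), applied to a linear path of cutoffs, $c(\beta H)$ does not depend on $\beta$ or $R$. We define $c(H)$ to be this number. One cutoff serves for a whole bounded subset of $\mathcal B$, so (a)--(d) and (f) carry over.

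It remains to prove (e). Let $\theta_s$ be an isotopy as in the definition of admissibility, generated by $K_s$. The family $H^s=H\circ\theta_s$ is bounded in $\mathcal B$, and
\[
\partial_sH^s=dH(X_{K_s})\circ\theta_s=-dK_s(X_H)\circ\theta_s .
\]
If $\gamma$ is a trajectory of $H^s$, then $\theta_s\gamma$ is a trajectory of $H$. Hence
\[
\int_0^1\partial_sH^s(\gamma(t))\,dt=K_s(\theta_s\gamma(0))-K_s(\theta_s\gamma(1)).
\]
By (b) we may take $C_\theta=2\sup|K|$. This completes the proof of Proposition \ref{propc}.\qed

\subsection{Proof of Theorem \ref{thmlarge}}\label{secmain}
The proof has five steps. The first two show that largeness behaves like a $\{0,1\}$-valued measure for decompositions along hypersurfaces. Decomposing $M$ by two functions also creates corners, and Steps 3 and 4 show that generic corners can be discarded.

\medskip\noindent
\textit{Step 1: Intersections, invariance and disjoint unions.}
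If two large sets were disjoint, there would be a smooth $H:M\to[-1,1]$ equal to $1$ near the first and to $-1$ near the second. Then $e(H)=e(-H)=+\infty$, contradicting duality.

Every $\psi\in\Ham(M,\omega)$ has an admissible lift. By quasi-invariance, $e(H\circ\psi)=+\infty$ if and only if $e(H)=+\infty$. So $\psi$ preserves largeness.

Next we show:
\begin{equation}\label{prime}
\text{if a finite disjoint union of closed sets is large, so is one of them.}
\end{equation}
It suffices to consider two disjoint closed sets $Z_1,Z_2$, neither of which is large. Choose $H_i:M\to[-1,1]$ equal to $1$ near $Z_i$ with $e(H_i)<+\infty$. After decreasing them, we may assume that the functions $H_i+1$ have disjoint supports. Then $H=H_1+H_2+1$ takes values in $[-1,1]$ and equals $1$ near $Z_1\cup Z_2$. By (c), adding a constant to a Hamiltonian adds the same constant to $c$. So the max formula gives $c(k\wh H)=\max_ic(k\wh H_i)$. Thus $e(H)<+\infty$, and $Z_1\cup Z_2$ is not large.

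\medskip\noindent
\textit{Step 2: If two closed sets cover $M$, then one of them is large.}
Suppose that $M=Z\cup Z'$ and that neither set is large. Choose $H,H':M\to[-1,1]$, equal to $1$ near $Z$ and $Z'$ respectively, with $e(H),e(H')<+\infty$. Since $\mathcal U$ is a non-principal ultrafilter, there is $C>0$ such that
\begin{equation}\label{manyk}
c(k\wh H)\le C\quad\text{and}\quad c(k\wh H')\le C
\end{equation}
hold simultaneously for infinitely many $k$.

The supports of $1-H$ and $1-H'$ are disjoint. Choose $F\in C^\infty(M)$ equal to $-2$ on the first and to $2$ on the second. Let $\chi:\R\to[-1,1]$ be smooth, with $\chi=-1$ on $(-\infty,-1]$, $\chi=1$ on $[1,\infty)$ and $\chi'>0$ on $(-1,1)$. Then
\[
-H'\le\chi(F+s)\le H\qquad\forall\ s\in[-1,1].
\]
Put $H^s_k=k\chi(\wh F+s)$ and $u_k(s)=c(H_k^s)$. For $k$ as in (\ref{manyk}), monotonicity and duality give $|u_k|\le C$ on $[-1,1]$.

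Let $\gamma$ be a twisted orbit of $H^s_k$. Along it $\wh F+s$ has a constant value $r$. Put $v=k\chi'(r)\ge0$. Then $\dot\gamma=vX_{\wh F}$, and $\partial_sH^s_k=v$ along $\gamma$.

Suppose that $v\le C+1$. Then the length of $\gamma$ is bounded independently of $k$ and $s$. As $\gamma$ is twisted, it stays in a fixed ball around $o$. So $|\int\gamma^*\lambda|\le C'$ for a constant $C'$ independent of $k$ and $s$. Moreover $\chi'(r)\le(C+1)/k$, which for large $k$ forces $|\chi(r)|\ge\frac12$. For large $k$ we conclude that
\[
|\mathcal A_{H^s_k}(\gamma)|\ge\tfrac k2-C'>C .
\]

Hence, for large $k$ satisfying (\ref{manyk}), every twisted orbit of $H_k^s$ of action $u_k(s)$ has $v>C+1$. The variation property gives $u_k'\ge C+1$ almost everywhere. So $u_k(1)-u_k(-1)\ge2C+2$, which contradicts $|u_k|\le C$.

\medskip\noindent
\textit{Step 3: Separating a torus from its reflection.}
Let $\wh T$ be a lift of a Lagrangian torus in $M$. We call it \emph{separable} if there are $\epsilon>0$ and an admissible $\theta$ such that
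\begin{equation}\label{sep}
\theta(N_\epsilon(\wh T))\cap\iota\theta(N_\epsilon(\wh T))=\emptyset .
\end{equation}

\begin{lemma}\label{lemsep}
Every lift $\wh T$ is separable, except possibly in the flat case when $\wh T$ is essential and $p(\wh T)=0$.
\end{lemma}
\begin{proof}
We use the notation of Section \ref{sectori} and begin with the flat case. If $\wh T$ is essential, Theorem \ref{thmDGI}, conjugated by a translation of the fibers, gives a compactly supported Hamiltonian diffeomorphism of $T^*T^2$ taking $\wh T/A$ to $T^2\times\{p(\wh T)\}$. If $p(\wh T)\neq0$, this torus is disjoint from its image under $\iota$. By compactness the lifted diffeomorphism satisfies (\ref{sep}) for small $\epsilon$.

If $\wh T$ is not essential, then $\dim E\le2$ and $E$ is not Lagrangian, so $E^\omega\not\subset E$. Choose $r$ with $N_1(\wh T)\subset N_r(E)$, and $w\in E^\omega$ with $d(w,E)>r$. The linear Hamiltonian $-\omega(w,\cdot)$ generates the translation by $w$ and descends to $\R^4/E$. Cut it off outside a large ball of $\R^4/E$. The resulting time-one map is admissible and takes $N_r(E)$ to $N_r(E+w)$. This set is disjoint from its reflection $N_r(E-w)$.

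Now let $\wh M=Y\times Y'$. The group $A$ acts on $Y$ by commuting semisimple isometries. If one of them has no fixed point, then it has a unique axis $\ell$, because $Y$ is negatively curved, and $A$ preserves $\ell$. Otherwise $A$ has bounded orbits in $Y$, and we let $\ell$ be any geodesic which misses the center of $Y$. In both cases the projection of $N_1(\wh T)$ to $Y$ lies in $N:=N_r(\ell)$ for some $r$. By our choice of $o$, in both cases $\ell$ misses the center.

The endpoints $\xi_\pm$ of $\ell$ on the unit sphere are therefore not antipodal. They are the only limit points of $N$ on that sphere. Pass to Darboux coordinates on $Y$, with Euclidean norm $|\cdot|$. After a unitary change of coordinates, the first real coordinate $x_1$ is a positive multiple of $\langle\xi_++\xi_-,\cdot\rangle$, so it is positive at both $\xi_\pm$. The change to Darboux coordinates is radial, so there are $\delta,a>0$ with
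\[
x_1(z)>\delta|z|-a\qquad\forall\ z\in N.
\]
Take the linear Hamiltonian whose time-one map increases $x_1$ by $a$. Multiply it by $\beta(|z|/R)$, where $\beta$ is a fixed compactly supported cutoff equal to $1$ on $[0,1]$. The resulting time-one map $\theta$ increases $x_1$ by $a$ on $\{|z|\le R-a\}$. It moves every point by a Euclidean distance which is bounded independently of $R$. So for large $R$ we have $\theta(N)\subset\{x_1>0\}$. The map $\theta\times\mathrm{id}_{Y'}$ is admissible and satisfies (\ref{sep}).
\end{proof}

From now on fix $\Phi=(F,G)$ with $\{F,G\}=0$. Call $b\in\R^2$ \emph{good} if it is a regular value of $\Phi$ and all lifts of all components of $\Phi^{-1}(b)$ are separable. Points outside $\Phi(M)$ are good.

\begin{lemma}\label{lemgood}
Almost every $b\in\R^2$ is good.
\end{lemma}
\begin{proof}
By Sard's theorem and Lemma \ref{lemsep}, we need only treat the flat case over a disc $D$ of regular values. There the lifts form countably many families $(\wh T_b)_{b\in D}$, and the stabilizer is constant in each family.

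For a family of essential lifts, the map $b\mapsto p(\wh T_b)$ is a local diffeomorphism. Indeed, its derivative in a direction $\dot b\ne0$ is, up to sign, the class of the closed form $\omega(\nu,\cdot)$ on $\wh T_b/A$, where $\nu$ is a vector field lifting $\dot b$. On the tangent fields $X_F$ and $X_G$ this form takes the constant values $\dot b_1$ and $\dot b_2$. It therefore has no zeros and is not exact. So $p(\wh T_b)=0$ for at most countably many $b$.
\end{proof}

\medskip\noindent
\textit{Step 4: Good fibers are negligible.}
\begin{lemma}\label{lemneg}
Let $b$ be good. There are an open disc $D$ centered at $b$ and a constant $C$ such that
\[
|c(h'\circ\wh\Phi)-c(h\circ\wh\Phi)|\le C
\]
for all $h,h'\in C^\infty(\R^2)$ with $\supp(h'-h)\subset D$.
\end{lemma}
\begin{proof}
Consider all lifts $\wh T$ of the components of $\Phi^{-1}(b)$. By Section \ref{sectori} there is $r$ such that each of them is within Hausdorff distance $r$ of a closed convex set $P$. Suppose that $N_1(\wh T)$ meets $\iota N_1(\wh T)$. Then the convex set $N_{r+1}(P)$ contains a pair $z,\iota z$, and so it contains their midpoint $o$. Thus $d(o,\wh T)\le2r+1$. This happens for only finitely many lifts, say $\wh T_1,\dots,\wh T_l$. Choose $\epsilon\le1$ and admissible maps $\theta_1,\dots,\theta_l$ which satisfy (\ref{sep}) for these lifts.

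Choose $D$ so small that $\Phi$ is a trivial fibration over $\overline D$ and each component of $\wh\Phi^{-1}(D)$ lies in the $\epsilon$-neighborhood of the lift which it contains. Let $U_j$ be the component containing $\wh T_j$. Write
\[
(h'-h)\circ\wh\Phi=K_0+K_1+\dots+K_l,
\]
where $K_j$ is supported in $U_j$ for $j\ge1$, and $K_0$ is supported in the remaining components. All $K_j$ lie in $\mathcal B$. For $0\le j\le l$ consider the family
\[
H^s=h\circ\wh\Phi+\sum_{i<j}K_i+sK_j,\qquad s\in[0,1].
\]
Each $H^s$ is locally a function of $\wh\Phi$. Its flow therefore preserves $\wh\Phi$, and with it every component of $\wh\Phi^{-1}(D)$.

An invariant set which is disjoint from its image under $\iota$ meets no twisted orbit. For $j=0$ it follows that $\partial_sH^s$ vanishes along all twisted orbits. By the variation property, $c(H^1)=c(H^0)$.

For $j\ge1$ the same argument applies to the family $H^s\circ\theta_j^{-1}$ and the invariant set $\theta_j(U_j)$. So $c(H^1\circ\theta_j^{-1})=c(H^0\circ\theta_j^{-1})$, and quasi-invariance gives $|c(H^1)-c(H^0)|\le2C_{\theta_j}$. The lemma follows with $C=2\sum_jC_{\theta_j}$.
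\end{proof}

We draw the following consequence. \emph{Let $B\subset\R^2$ be closed with $\Phi^{-1}(B)$ large, and let $b$ be good. Then $\Phi^{-1}(B\setminus D')$ is large for some open disc $D'$ centered at $b$.}

To see this, take $D'$ with closure in the disc $D$ of Lemma \ref{lemneg}. Let $H:M\to[-1,1]$ equal $1$ near $\Phi^{-1}(B\setminus D')$. The compact set $\Phi(\supp(1-H))$ misses $B\setminus D'$. Choose a smooth $h:\R^2\to[-1,1]$ equal to $-1$ on the former set and to $1$ near the latter. Then $h\circ\Phi\le H$.

Let $\beta:\R^2\to[0,1]$ be smooth, supported in $D$ and equal to $1$ near $\overline{D'}$. The function $h'=h+\beta(1-h)$ takes values in $[-1,1]$ and equals $1$ near $B$. So $e(h'\circ\Phi)=+\infty$. Applying Lemma \ref{lemneg} to $kh$ and $kh'$, we get $e(H)\ge e(h\circ\Phi)=+\infty$, as claimed.

\medskip\noindent
\textit{Step 5: The checkerboard.}
Fix $\delta>0$. By Lemma \ref{lemgood}, some translate of the lattice $\delta\Z^2$ consists of good points. Color the closed squares of the corresponding grid black and white like a checkerboard, and keep only the finitely many squares which meet $\Phi(M)$. By Step 2, the union $B$ of the squares of one color has a large preimage.

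Squares of the same color meet only at vertices of the grid. Applying Step 4 finitely many times, we remove from $B$ an open disc around each of its vertices while keeping the preimage large. What remains is a finite disjoint union of closed sets, each contained in one square. By (\ref{prime}), some square $B_\delta$ of side $\delta$ has a large preimage.

Along a sequence $\delta\to0$ the squares $B_\delta$ converge to a point $b\in\Phi(M)$. Every open neighborhood of $\Phi^{-1}(b)$ contains $\Phi^{-1}(B_\delta)$ for some $\delta$. So a smooth function $H:M\to[-1,1]$ which equals $1$ near $\Phi^{-1}(b)$ equals $1$ near a large set, and $e(H)=+\infty$. Hence the fiber $\Phi^{-1}(b)$ is large.\qed

\begin{thebibliography}{99}
\bibitem{Aa} J. F. Aarnes. Quasi-states and quasi-measures. \emph{Adv. Math.} 86 (1991).
\bibitem{BS} J.-F. Barraud and L. S. Su\'arez. The fundamental group of a rigid Lagrangian cobordism. \emph{Ann. Math. Qu\'e.} 43 (2019). arXiv:1702.02345.
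\bibitem{Bis} M. R. Bisgaard. Invariants of Lagrangian cobordisms via spectral numbers. arXiv:1605.06144.
\bibitem{BH} M. R. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\bibitem{DZ} A. Dickstein and F. Zapolsky. Constraints on symplectic quasi-states. Preprint, 2024.
\bibitem{DGI} G. Dimitroglou Rizell, E. Goodman and A. Ivrii. Lagrangian isotopy of tori in $S^2\times S^2$ and $\C P^2$. \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem{En} M. Entov. Quasi-morphisms and quasi-states in symplectic topology. \emph{Proceedings of the ICM}, Seoul, 2014.
\bibitem{EP03} M. Entov and L. Polterovich. Calabi quasimorphism and quantum homology. \emph{Int. Math. Res. Not.} (2003).
\bibitem{EP06} M. Entov and L. Polterovich. Quasi-states and symplectic intersections. \emph{Comment. Math. Helv.} 81 (2006).
\bibitem{EPZ} M. Entov, L. Polterovich and F. Zapolsky. Quasi-morphisms and the Poisson bracket. \emph{Pure Appl. Math. Q.} 3 (2007).
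\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. Spectral invariants with bulk, quasimorphisms and Lagrangian Floer theory. arXiv:1105.5123.
\bibitem{HLS} V. Humili\`ere, F. Le Roux and S. Seyfaddini. Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces. \emph{Geom. Topol.} 20 (2016).
\bibitem{LZ} R. Leclercq and F. Zapolsky. Spectral invariants for monotone Lagrangians. \emph{J. Topol. Anal.} 10 (2018).
\bibitem{MVZ} A. Monzner, N. Vichery and F. Zapolsky. Partial quasi-morphisms and quasi-states on cotangent bundles, and symplectic homogenization. arXiv:1111.0287.
\bibitem{Os} Y. Ostrover. A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds. \emph{Commun. Contemp. Math.} 5 (2003).
\bibitem{PR} L. Polterovich and D. Rosen. \emph{Function theory on symplectic manifolds}. CRM Monograph Series 34, AMS, 2014.
\bibitem{Py} P. Py. Quasi-morphismes et invariant de Calabi. \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (2006).
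\bibitem{Ro} A. Royer. Wigner function as the expectation value of a parity operator. \emph{Phys. Rev. A} 15 (1977).
\bibitem{Sh} E. Shelukhin. Symplectic cohomology and a conjecture of Viterbo. arXiv:1904.06798.
\bibitem{Si} J.-C. Sikorav. Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne. \emph{Comment. Math. Helv.} 62 (1987).
\bibitem{Th} D. Th\'eret. A complete proof of Viterbo's uniqueness theorem on generating functions. \emph{Topology Appl.} 96 (1999).
\bibitem{Us} M. Usher. Deformed Hamiltonian Floer theories, capacity estimates and Calabi quasimorphisms. \emph{Geom. Topol.} 15 (2011).
\bibitem{Vi} C. Viterbo. Symplectic topology as the geometry of generating functions. \emph{Math. Ann.} 292 (1992).
\bibitem{Wh} R. F. Wheeler. Quasi-measures and dimension theory. \emph{Topology Appl.} 66 (1995).
\end{thebibliography}
\end{document}
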